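\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\title{Log del Pezzo surfaces have at most $\rho+4$ singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, for every $\rho$, the largest number of singular points on a
log del Pezzo surface of Picard number $\rho$. It is $\rho+4$ for all
$\rho\geq2$, in characteristic zero and in characteristic $p>5$. For complex
surfaces of Fano type, the largest number is $\rho+5$ for all $\rho\geq3$.
These results extend Belousov's theorem for $\rho=1$, and replace the bound
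$2\rho+2$ of Liu and Xie by the optimal ones.
\end{abstract}
\maketitle

\section{Introduction}

Log del Pezzo surfaces are the two-dimensional Fano varieties of the minimal
model program. They form an unbounded family even when the Picard number
$\rho$ is fixed, but the number of their singular points is strongly
restricted. Over $\CC$, Keel and McKernan \cite{KeMc} deduced from an orbifold
Bogomolov--Miyaoka--Yau inequality that there are at most five singular points
when $\rho=1$. Belousov \cite{Bel} lowered this to the optimal number four,
and Lacini \cite{Lac} extended that bound to characteristic $p>5$. The purpose
of this paper is to find the optimal number for every $\rho$.

H\"attig, Hausen and Springer treated higher Picard numbers in the presence of
a torus action (\cite{HHS}, Proposition 9.8). The general bound is due to Liu
and Xie \cite{LX}: a complex log del Pezzo surface, or more generally a
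surface of Fano type, has at most $2\rho+2$ singular points. They showed that
this is attained for $\rho\leq2$, left open whether it is optimal for larger
$\rho$, and guessed that a bound of the form $\rho+C$ holds for a class of
surfaces containing these (\cite{LX}, Section 4).

Our main results, Theorems \ref{delpezzo} and \ref{fanotype}, give the bounds
$\rho+4$ for log del Pezzo surfaces and $\rho+5$ for surfaces of Fano type,
together with examples attaining them. Combined with the work just mentioned,
they show that the largest number of singular points over $\CC$ is exactly as
follows.
\[
\begin{array}{l|ccc}
 & \rho=1 & \rho=2 & \rho\geq3\\ \hline
\text{log del Pezzo} & 4 & 6 & \rho+4\\
\text{Fano type} & 4 & 6 & \rho+5
\end{array}
\]

The factor $2$ in the bound of \cite{LX} arises because an extremal
contraction can remove two singular points. In Section \ref{sec-primitive} we
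reduce to surfaces on which every birational extremal contraction does so, and
on which every negative curve has one of two explicit forms. We call these
surfaces primitive. Only one of the two forms occurs on a log del Pezzo
surface, and in Section \ref{sec-delpezzo} we use the intersection form to
show that a primitive log del Pezzo surface has $\rho\leq3$. Surfaces of Fano
type are the subject of Section \ref{sec-fanotype}, where we study how the two
kinds of curves meet, using the resolution graphs of log terminal
singularities. That argument needs an estimate for the number of singular
points in terms of a $\PP^1$-fibration on the minimal resolution (Theorem
\ref{fibration}), whose proof we defer to Section \ref{sec-fibration}.

\subsection{Definitions}

The ground field is algebraically closed. Its characteristic is arbitrary in
Sections \ref{sec-primitive} and \ref{sec-delpezzo} unless we say otherwise,
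and it is $\CC$ afterwards. Surfaces are normal and projective. A surface $X$
is of \emph{Fano type} if there is an effective $\QQ$-divisor $B$ such that
$(X,B)$ is klt and $-(K_X+B)$ is ample. It is a \emph{log del Pezzo surface}
if we can take $B=0$. We write $s(X)$ for the number of singular points and
\[
\delta(X)=s(X)-\rho(X).
\]
Throughout, $\pi:Y\to X$ is the minimal resolution, $D$ is its reduced
exceptional divisor, and $\tilde\Gamma\subset Y$ is the strict transform of a
curve $\Gamma\subset X$. A \emph{negative curve} is an irreducible curve with
negative self-intersection. A union of curves is \emph{negative definite} if
its intersection matrix is.

We use the following standard facts about a surface $X$ of Fano type (cf.
\cite{KoMo}, \cite{Kol}, and \cite{Tan1}, \cite{Tan2} in positive
characteristic).
\begin{enumerate}
\item[(F1)] $X$ is rational and $\QQ$-factorial, its cone of curves is spanned
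by finitely many curves, and nef divisors are semiample. So negative definite
curves can be contracted. If $\rho(X)\geq2$, an extremal ray is spanned by a
negative curve, unless $\rho(X)=2$ and it is spanned by the fibres of a
$\PP^1$-fibration with irreducible fibres. As $-K_X$ is big, $K_X$ has
negative degree on every nonzero effective nef divisor.

\item[(F2)] The image of $X$ under a birational morphism is of Fano type, and
is log del Pezzo if $X$ is. The divisor $B_Y$ defined by
$K_Y+B_Y=\pi^*(K_X+B)$ is effective, and $Y$ is of Fano type.

\item[(F3)] The exceptional curves on the minimal resolution of a log terminal
point are smooth and rational, with simple normal crossings. They form either
a chain, in which case the point is called \emph{cyclic}, or a fork. A fork
consists of one curve meeting an end of each of three chains, whose
determinants are $(2,2,r)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.
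\end{enumerate}
A \emph{cluster} on a smooth surface of Fano type is a connected reduced curve
which is negative definite or is the support of a fibre of a
$\PP^1$-fibration. By (F1)--(F3), a cluster is a tree of smooth rational
curves with simple normal crossings. This remains true after one of its
$(-1)$-curves is contracted, which gives the next fact.
\begin{enumerate}
\item[(F4)] A $(-1)$-curve in a cluster meets at most two other components.
\end{enumerate}

\section{Primitive surfaces}\label{sec-primitive}

In this section $X$ is a surface of Fano type. We describe two kinds of
negative curves whose contraction lowers $\delta$, and show that for the
purpose of bounding $\delta$ all other negative curves can be removed.

Let $j\geq1$. Blow up a smooth point $x$ of a surface, and then $j$ more times
blow up a point which lies on the newest exceptional curve and on no other.
Call the exceptional curves $R_1,\ldots,R_{j+1}$. Finally blow up
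$R_j\cap R_{j+1}$, with exceptional curve $\tilde E$. We obtain the chain
\begin{equation}\label{chain}
\begin{array}{cccccc}
R_1&\cdots&R_{j-1}&R_j&\tilde E&R_{j+1}\\
-2&\cdots&-2&-3&-1&-2
\end{array}
\end{equation}
with the indicated self-intersections. This is the exceptional locus of the
embedded resolution of the cusp $y^2=z^{2j+1}$.

\begin{definition}
Let $X\to X'$ be the contraction of a negative curve, and let $Y\to Y'$ be the
induced morphism of minimal resolutions.
\begin{enumerate}
\item The curve is a \emph{cusp curve} of \emph{weight} $b=2j+1$ if it is
contracted to a smooth point, $Y\to Y'$ is the above sequence of blowups, and
its strict transform is the curve $\tilde E$ in \eqref{chain}.
\item The curve is \emph{central} if $Y=Y'$ and its strict transform is the
branching curve of a fork over $X'$.
\end{enumerate}
We call $X$ \emph{primitive} if every negative curve on $X$ is a cusp curve or
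is central.
\end{definition}

A cusp curve $E$ contains two singular points: its \emph{node}, the image of
$R_{j+1}$, and its \emph{odd point}, the image of $R_1,\ldots,R_j$. Their
determinants are $2$ and $b$. From \eqref{chain} we compute
\begin{gather}
2b\,\pi^*E=\sum_{i=1}^{j}2iR_i+2b\tilde E+bR_{j+1},\label{pullback}\\
E^2=-\frac1{2b},\qquad K_X\cdot E=-\frac{b+1}{2b},\qquad
K_{X'}^2-K_X^2=\frac{(b+1)^2}{2b}\geq\frac83.\label{numbers}
\end{gather}
A central curve $C$ contains three singular points and satisfies
$K_X\cdot C\geq K_Y\cdot\tilde C\geq0$. In particular, a log del Pezzo surface
has no central curves. Contracting a curve of either kind lowers $\delta$ by
exactly one.

\begin{proposition}\label{reduction}
There is a primitive surface $X^\circ$ of Fano type with
$\delta(X^\circ)\geq\delta(X)$. If $X$ is log del Pezzo, then $X^\circ$ can be
taken to be log del Pezzo.
\end{proposition}

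\begin{proof}
We use induction on $\rho(X)+\rho(Y)$. Suppose that $\Gamma$ is a negative
curve which is neither a cusp curve nor central, and let $X\to X'$ be its
contraction. Then $\Gamma$ contains at most two singular points (cf.
\cite{LX}, Lemma 3.2). Indeed, otherwise $\tilde\Gamma$ is not a $(-1)$-curve
by (F4), so $Y$ is the minimal resolution of $X'$, and $\Gamma$ is central by
(F3).

If $\delta(X')\geq\delta(X)$, we replace $X$ by $X'$. In the remaining case,
$\Gamma$ contains two singular points and is contracted to a smooth point $x$.
The only $(-1)$-curve contracted by $Y\to Y'$ is $\tilde\Gamma$, so each centre
in this sequence of blowups after the first lies on the newest exceptional
curve. As $\tilde\Gamma$ has two neighbours, the last centre lies on two
exceptional curves. Stop after blowing up the first centre with this property.
This gives a factorisation $Y\to Y^\flat\to Y'$ in which the fibre of
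$Y^\flat$ over $x$ is a chain \eqref{chain}. We have $Y^\flat\neq Y$, since
$\Gamma$ is not a cusp curve. Contract the $R_i$ and the exceptional curves of
$Y'\to X'$. We obtain a surface $X^\flat$ of Fano type, with a cusp curve $E$
and with the same $s$ and $\rho$ as $X$. We replace $X$ by $X^\flat$.

It remains to check that $-K_{X^\flat}$ is ample if $-K_X$ is. Write
$P=-\pi^*K_X=-(K_Y+N)$, where $N\geq0$ is supported on $D$. The pushforward of
$P$ to $X^\flat$ is $P^\flat=-(K_{X^\flat}+\nu E)$ with $\nu\geq0$. Let
$G\neq E$ be an irreducible curve on $X^\flat$. Its strict transform $G_Y$ is
not in $D$. As $P$ is nef, we get
\[
-K_{X^\flat}\cdot G\geq P^\flat\cdot G\geq P\cdot G_Y>0.
\]
Also $-K_{X^\flat}\cdot E>0$ by \eqref{numbers}. So $-K_{X^\flat}$ is ample by
(F1).
\end{proof}

The next three lemmas restrict the ways in which these curves can meet.

\begin{lemma}\label{twocusps}
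Let $E_1,E_2$ be distinct cusp curves which meet. Then the image of $E_2$
under the contraction $X\to X'$ of $E_1$ has positive self-intersection.
\end{lemma}

\begin{proof}
The image of the $(-1)$-curve $\tilde E_2$ on $Y'$ passes through the first
centre of $Y\to Y'$, so its self-intersection is nonnegative. This number does
not decrease on passing to $X'$, so we may assume that it is zero. Then
$\tilde E_2$ meets the chain of $E_1$ only in $R_1$, and $E_1,E_2$ share only
one singular point. The image of $E_2$ therefore passes through a singular
point of $X'$, and the self-intersection increases strictly.
\end{proof}

\begin{lemma}\label{centraldisjoint}
Central curves are pairwise disjoint. If $X$ is primitive, then every
irreducible curve on $Y$ of self-intersection at most $-2$ lies in $D$ or is
the strict transform of a central curve.
\end{lemma}

\begin{proof}
By adjunction, $K_Y$ is nonnegative on curves of self-intersection at most
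$-2$. Any finite union of such curves is negative definite. Otherwise a
Perron--Frobenius eigenvector of the intersection matrix would be a nonzero
effective nef divisor, contrary to (F1). Adding $D$ to such a curve, we see
that the curve lies in $D$ or has negative image on $X$. This gives the second
assertion. If two central curves met, their preimage would be a negative
definite cluster with two branching curves and no $(-1)$-curve, contrary to
(F3).
\end{proof}

\begin{lemma}\label{onefork}
A cluster has at most one component which meets three other components of
self-intersection at most $-2$.
\end{lemma}

\begin{proof}
Suppose that there are two, $\Gamma_1$ and $\Gamma_2$. Take the path joining
them, and for each $i$ add two neighbours of $\Gamma_i$ which are off the path
and have self-intersection at most $-2$. In this smaller cluster, contract
$(-1)$-curves until none is left. While $\Gamma_1$ and $\Gamma_2$ survive, the
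four added curves are unaffected and each $\Gamma_i$ has three neighbours. So
by (F4) neither $\Gamma_i$ is ever contracted. The final cluster has two
branching curves. But it is a chain, a fork or a smooth fibre.
\end{proof}

\section{Log del Pezzo surfaces}\label{sec-delpezzo}

We now prove the first of our two bounds.

\begin{theorem}\label{delpezzo}
Let $X$ be a log del Pezzo surface in characteristic $0$ or $p>5$. Then
$s(X)\leq\rho(X)+4$. Equality is attained for every Picard number
$\rho\geq2$.
\end{theorem}

The characteristic enters the upper bound only through the following result
(\cite{Bel}, Theorem 1.1, and \cite{Lac}, Corollary 1.2).

\begin{theorem}[Belousov, Lacini]\label{rankone}
In characteristic $0$ or $p>5$, a log del Pezzo surface of Picard number one
has at most four singular points.
\end{theorem}

We first give the surfaces which attain the bound.

\begin{example}\label{exdelpezzo}
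Let $\rho\geq2$, choose a prime $M>\rho^2$, and put $v_i=(i,M-i^2)$ for
$1\leq i\leq\rho$. The $2\rho$ vectors $\pm v_i$ are primitive and are the
vertices of a convex polygon. The cones over its edges define a toric log del
Pezzo surface $T$. Since $\det(v_i,v_l)=(i-l)(M+il)$, all $2\rho$ torus fixed
points are singular.

Inversion on the torus extends to an involution $\iota$ of $T$. It has no
fixed point on the boundary, and in characteristic different from $2$ it has
four fixed points $(\pm1,\pm1)$ in the torus. So $X=T/\iota$ is a log del
Pezzo surface with four $A_1$ points and $\rho$ other singular points. The
boundary curves form $\rho$ orbits, and no nontrivial character of the torus
is invariant, so $\rho(X)=\rho$.
\end{example}

By Proposition \ref{reduction}, the upper bound is a question about surfaces
whose negative curves are all cusp curves. In the next proof we pick the side
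of the nef cone which is farthest from $-K_X$ and study its two neighbours.
This device is taken from Nikulin's method of narrow parts of hyperbolic
polyhedra \cite{Nik}.

\begin{proposition}\label{allcusp}
Let $X$ be a surface of Fano type with $\rho(X)\geq3$ on which every negative
curve is a cusp curve. Then $\rho(X)=3$, and $X$ has exactly five singular
points, all of them cyclic.
\end{proposition}

\begin{proof}
By (F1) and \eqref{numbers}, $-K_X$ is ample. If we contract a cusp curve,
then by Lemma \ref{twocusps} no negative curve passes through its image. So
all negative curves on the new surface are again cusp curves, and $K^2$ has
increased by at least $8/3$. Hence it suffices to treat the case $\rho(X)=3$,
provided that we also prove $K_X^2\leq8/3$ in that case.

Two negative curves which span a face of the cone of curves are orthogonal to
a nonzero nef class. By the Hodge index theorem their span is negative
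semidefinite, so they are disjoint by Lemma \ref{twocusps}. Let $E_0$ be a
negative curve of the largest weight, and let $E_1,E_2$ span the two adjacent
extremal rays. Then $E_1,E_2$ form a basis of $E_0^\perp$, which has signature
$(1,1)$. Let $b_i$ be the weight of $E_i$ and put
\[
\kappa_i=\frac{b_i+1}{\sqrt{2b_i}},\qquad
\gamma=2\sqrt{b_1b_2}\,E_1\cdot E_2.
\]
The class $\sqrt{2b_i}\,E_i$ has square $-1$ and anticanonical degree
$\kappa_i$. So $\gamma>1$, and since $\kappa_1,\kappa_2\leq\kappa_0$ we have
\begin{equation}\label{narrow}
0<K_X^2=\frac{\kappa_1^2+\kappa_2^2+2\gamma\kappa_1\kappa_2}{\gamma^2-1}
-\kappa_0^2\leq\Bigl(\frac{2}{\gamma-1}-1\Bigr)\kappa_0^2.
\end{equation}
Thus $\gamma<3$, and therefore $0<E_1\cdot E_2<1/2$.

By \eqref{pullback}, $E_1\cdot E_2$ is the sum of $\tilde E_1\cdot\tilde E_2$,
a term $1/2$ if the curves have the same node, and a term $j/b$ if they have
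the same odd point, of determinant $b=2j+1$. So only the last term is present,
and $\gamma=2j$. It follows that $\gamma=2$ and $b_1=b_2=3$. Now
\eqref{narrow} gives $K_X^2=16/3-\kappa_0^2\leq8/3$.

Let $X\to W$ be the contraction of $E_0$. On the minimal resolution of $W$,
the preimage of $E_1\cup E_2$ is a chain with self-intersections
$-2,-1,-3,-1,-2$. Contracting its three middle curves leaves two smooth
rational curves of self-intersection zero which meet once. They define a
birational morphism to $\PP^1\times\PP^1$. If this were not an isomorphism, we
would obtain a $(-1)$-curve disjoint from the chain. Its image on $W$ would be
a curve orthogonal to $E_1$ and $E_2$, which is impossible as $\rho(W)=2$.
Hence the minimal resolution of $W$ has Picard number five, and its only
exceptional curves are the three in the chain. So $W$ has three singular
points and $X$ has five, all cyclic.
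\end{proof}

\subsection{Proof of Theorem \ref{delpezzo}}

By Example \ref{exdelpezzo} and Proposition \ref{reduction}, we need only
prove that $\delta(X)\leq4$ for a primitive log del Pezzo surface $X$. If
$\rho(X)\geq3$, then $\delta(X)=2$ by Proposition \ref{allcusp}. If
$\rho(X)=1$, then $\delta(X)\leq3$ by Theorem \ref{rankone}. If $\rho(X)=2$
and there is a negative curve, we contract it and obtain $\delta(X)\leq4$.

In the remaining case, $\rho(X)=2$ and $X$ has a $\PP^1$-fibration with
irreducible fibres. Over $\CC$ this is covered by \cite{LX}, Lemma 3.4. The
following argument works in any characteristic. Let $r$ be the number of
singular fibres on $Y$. Each has a unique component outside $D$, which is its
only $(-1)$-curve. So $s(X)\leq2r$ by (F4). Contract such a fibre to a pair of
$(-1)$-curves. Their common point must be a centre of this contraction, for
otherwise the original fibre would have two $(-1)$-curves. Hence $Y$ can be
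contracted to a smooth surface $Y'$ whose $r$ singular fibres are chains with
self-intersections $-2,-1,-2$. The pushforward of $-\pi^*K_X$ is a nef and big
divisor $-(K_{Y'}+N')$, where $N'$ is effective and vertical. Since
$K_{Y'}\cdot N'\leq0$ and $N'^2\leq0$, we get
\[
0<(K_{Y'}+N')^2\leq K_{Y'}^2=8-2r.
\]
So $r\leq3$ and $s(X)\leq6$. \qed

\section{Surfaces of Fano type}\label{sec-fanotype}

From now on we work over $\CC$. Allowing a boundary raises the bound by
exactly one.

\begin{theorem}\label{fanotype}
Let $X$ be a complex surface of Fano type. Then $s(X)\leq\rho(X)+5$. Equality
is attained for every Picard number $\rho\geq3$.
\end{theorem}

\begin{example}\label{exfanotype}
Let $\rho\geq3$, and let $T$ be the projective toric surface with rays
\[
(\pm1,0),\quad(0,\pm1),\quad(\pm2,\pm(2i+1))\quad\text{for }1\leq i\leq\rho-2.
\]
All $4(\rho-1)$ torus fixed points are singular. The commuting involutions
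\[
g_1(x,y)=(-x,y^{-1}),\qquad g_2(x,y)=(x^{-1},-y)
\]
extend to $T$. They generate a group $G$ of order four which permutes the
torus fixed points freely. Each nontrivial element of $G$ fixes exactly four
points, all smooth. For $g_1$ they are the points $y=\pm1$ on the curves of
the rays $(\pm1,0)$, and similarly for $g_2$. For $g_1g_2$ they are the points
$x^2=y^2=-1$. These twelve points form six orbits. So $X=T/G$ has
$(\rho-1)+6$ singular points. The boundary curves form $\rho$ orbits and $G$
fixes no nonzero vector of the character lattice, so $\rho(X)=\rho$. Finally,
$T$ is of Fano type and $T\to X$ is \'etale in codimension one. Averaging a
boundary over $G$ shows that $X$ is of Fano type.
\end{example}

For the upper bound we may assume, by Proposition \ref{reduction}, that $X$ is
primitive. We do so until the end of Section \ref{sec-fibration}, and we fix
$B$ and $B_Y$ as in (F2).

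Our main tool is the following estimate. Let $Y\to\PP^1$ be a
$\PP^1$-fibration, and suppose that the horizontal part $H$ of $D$ consists of
$h\geq0$ sections. For a fibre $F=\sum m_\Gamma\Gamma$, let $D_F$ be the sum
of the components of $D$ which lie in $F$. Let $c(F)$ be the number of
connected components of $D_F$, and let $\ell(F)$ be the number of irreducible
components of $F$ outside $D$. We define
\[
w(F)=c(F)-\ell(F)+1-H\cdot D_F,\qquad
d(F)=\max_{\Gamma\subset F}
\Bigl(1-\frac{1-\operatorname{coeff}_\Gamma B_Y}{m_\Gamma}\Bigr).
\]
Note that $d(F)\geq0$, and that $w(F)=0$ if $F$ is smooth.

\begin{theorem}\label{fibration}
In this situation,
\[
\delta(X)\leq2h-2+\sum_Fw(F)\qquad\text{and}\qquad\sum_Fd(F)<2.
\]
Moreover, every fibre $F$ has the following properties.
\begin{enumerate}
\item We have $w(F)\leq3$. If $w(F)\geq1$, then $d(F)\geq1/2$. If $w(F)=3$,
then $d(F)\geq3/4$. In particular, $w(F)\leq4d(F)$.
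\item Suppose that some component of $H$ meets $F$ in a curve which is not the
strict transform of a central curve. Then $w(F)\leq2$, and if $w(F)=2$, then
$d(F)\geq3/4$.
\end{enumerate}
\end{theorem}

We prove this in Section \ref{sec-fibration}. The work in the present section
is to find a suitable fibration, or else to reduce to the situation of Section
\ref{sec-delpezzo}.

\subsection{Linked curves}

Let $C$ be a central curve whose singular points have determinants
$r_1,r_2,r_3$. Put
\[
\chi=\frac1{r_1}+\frac1{r_2}+\frac1{r_3}-1,\qquad
\alpha(C)=\frac{\chi}{-C^2}.
\]
Adjunction gives $(K_X+C)\cdot C=-\chi$. So $K_X+(1-\alpha(C))C$ is the
pullback of the canonical divisor under the contraction of $C$. Since
$(K_X+B)\cdot C<0$, we have
\begin{equation}\label{coefficient}
\operatorname{coeff}_CB>1-\alpha(C).
\end{equation}

For a cusp curve $E$ of weight $b$, put $u(E,C)=2b\,E\cdot C$. We say that $E$
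meets $C$ \emph{simply} if $\tilde E\cap\tilde C=\emptyset$ and $E\cap C$ is a
single point. Then $\tilde C$ meets the chain \eqref{chain} once,
transversally, in $R_1$, $R_j$ or $R_{j+1}$. By \eqref{pullback}, $u(E,C)=b$
if the common point is the node, and $u(E,C)\geq2$ if it is the odd point. If
$E$ meets $C$ but not simply, then either $u(E,C)\geq2b$, or $C$ contains both
singular points of $E$ and $u(E,C)\geq b+2$.

We say that $E$ and $C$ are \emph{linked} if they meet and $E\cup C$ is
negative definite. In that case the preimage of $E\cup C$ is a cluster. It is
a tree and satisfies (F4), so $E$ meets $C$ simply.

\begin{lemma}\label{alpha}
If $C$ is linked with a cusp curve $E$ of weight $b$, then
$\alpha(C)\leq1/(b+2)$. In particular, $\alpha(C)\leq1/5$.
\end{lemma}

\begin{proof}
Let $C'$ be the image of $C$ under the contraction of $E$, and put
$e=-C'^2>0$. Then
\begin{equation}\label{square}
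-C^2=e+\frac{u(E,C)^2}{2b}.
\end{equation}
Let $r_1\leq r_2$ be the determinants of the two singular points on $C'$. The
number $C'^2$ is an integer plus $q_1/r_1+q_2/r_2$, where $0<q_i<r_i$ are
integers. So $e\geq1$ if $(r_1,r_2)=(2,2)$, and $e\geq1/6$ if
$(r_1,r_2)=(2,3)$. By (F3), the possibilities are as follows.
\[
\begin{array}{l|l|c|c|c}
E\cap C&(r_1,r_2)&\chi\leq&-C^2\geq&\alpha(C)\leq\\ \hline
\text{node}&(2,2)&1/2&1+b/2&1/(b+2)\\
\text{node}&(2,3)&1/3&1/6+b/2&2/(3b+1)\\
\text{node}&\text{other}&1/4&b/2&1/(2b)\\
\text{odd point}&(2,2)&1/b&1+2/b&1/(b+2)\\
\text{odd point, }b=3&(2,3)&1/6&5/6&1/5\\
\text{odd point, }b=3&(2,4),(2,5)&1/12&2/3&1/8\\
\text{odd point, }b=5&(2,3)&1/30&2/5&1/12
\end{array}
\]
As $b\geq3$, every entry of the last column is at most $1/(b+2)$.
\end{proof}

\begin{lemma}\label{linked}
Let $E$ be a cusp curve which is linked with a central curve $C$.
\begin{enumerate}
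\item $E$ is linked with no other central curve.
\item If a cusp curve $E'$ is disjoint from $E$ and meets $C$, then it meets
$C$ simply.
\end{enumerate}
\end{lemma}

\begin{proof}
We first record an inequality. Let $G$ be a cusp curve of weight $b_G$, and
let $C_i$ be distinct central curves whose union with $G$ is not negative
definite. The $C_i$ are disjoint, so we can contract them, and the image of
$G$ is then nef. By (F1) it has negative canonical degree. By \eqref{numbers},
this says that
\begin{equation}\label{degree}
\sum_i(1-\alpha(C_i))\,u(G,C_i)<b_G+1.
\end{equation}

Suppose that $E$ has weight $b$ and is linked with two central curves
$C_1,C_2$. They are disjoint, so one contains the node of $E$ and the other
contains the odd point. Hence $u(E,C_1)+u(E,C_2)\geq b+2$. By Lemma
\ref{onefork}, $E\cup C_1\cup C_2$ is not negative definite. But by Lemma
\ref{alpha} the left side of \eqref{degree} is at least $b+1$. This proves
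part 1.

Suppose that $E'$ has weight $b'$ and meets $C$, but not simply. Then
$E'\cup C$ is not negative definite, so $(1-\alpha(C))\,u(E',C)<b'+1$. As
$\alpha(C)\leq1/5$, this rules out $u(E',C)\geq2b'$. So $C$ contains both
singular points of $E'$, and $u(E',C)\geq b'+2$ gives $\alpha(C)>1/(b'+2)$. In
particular $b'\geq5$. The third singular point of $C$ lies on $E$, and by (F3)
there are two cases. If it is the node of $E$, then $\chi=1/b'$ and
$-C^2>3/2$ by \eqref{square}, so $\alpha(C)<2/(3b')<1/(b'+2)$. If it is the
odd point of $E$, then $(b,b')=(3,5)$, $\chi=1/30$ and $-C^2>2/3$, so
$\alpha(C)<1/20$. Both cases are contradictory, which proves part 2.
\end{proof}

\subsection{Finding a fibration}

\begin{proposition}\label{linkedcase}
If $X$ has a $\PP^1$-fibration, or contains a pair of linked curves, then
$\delta(X)\leq5$.
\end{proposition}

\begin{proof}
A $\PP^1$-fibration on $X$ gives one on $Y$ with $h=0$. By Theorem
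\ref{fibration}, $\sum w(F)\leq4\sum d(F)<8$, so $\delta(X)\leq5$. We may
therefore assume that $X$ has no $\PP^1$-fibration.

Let $C$ be a central curve which is linked with some cusp curve. Choose a
maximal set $E_1,\ldots,E_q$ of pairwise disjoint cusp curves which meet $C$
and whose union with $C$ is negative definite. Then $q\geq1$. Let $X\to Z$ be
the contraction of the $E_i$. The image $C_Z$ of $C$ is a negative curve. Some
extremal ray of $Z$ has positive intersection with $C_Z$, and by (F1) it is
spanned by a negative curve. Let $E\subset X$ be the strict transform of that
curve. Then $E\neq C$, and $E\cup E_1\cup\cdots\cup E_q$ is negative definite.

If $E$ were central, it would be disjoint from $C$. It would then meet some
$E_i$ and be linked with it, contrary to Lemma \ref{linked}(1). So $E$ is a
cusp curve. It is disjoint from the $E_i$ by Lemma \ref{twocusps}, so it meets
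$C$, and it does so simply by Lemma \ref{linked}(2). The curves
$E_1,\ldots,E_q,E$ meet $C$ in distinct singular points, so $q\leq2$.

Let $Z\to Z'$ be the contraction of $E$. By maximality, the image of $C$ on
$Z'$ has nonnegative self-intersection. It contains $2-q\leq1$ singular
points, and such a point contributes less than $1$ to the self-intersection.
So its strict transform on the minimal resolution of $Z'$ is a smooth rational
curve of self-intersection $n\geq0$. On the minimal resolution of $Z$ the
corresponding curve is negative. Use the notation \eqref{chain} for $E$. The
centres of that sequence of blowups which lie on the transforms of $C$ form an
initial segment of length at most $j+1$. Hence $n\leq j$, and after the first
$n$ blowups the transform of $C$ has self-intersection zero and contains the
next centre. It is a fibre of a $\PP^1$-fibration, which we pull back to $Y$.

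The horizontal components of $D$ are $R_n$, if $n\geq1$, and the neighbour of
$\tilde C$ over the remaining singular point of $C$, if $q=1$. They are
sections. Put $\epsilon=1$ if $n=0$, and $\epsilon=0$ otherwise. Then
$h=3-q-\epsilon\leq2$. The fibre $F_0$ containing $\tilde C$ consists of
$\tilde C$, the chains \eqref{chain} of $E_1,\ldots,E_q$, and the curves
$R_{n+1},\ldots,R_{j+1},\tilde E$. We have $\ell(F_0)=q+2$, and
\[
\bigl(c(F_0),\,H\cdot D_{F_0}\bigr)=
\begin{cases}
(2q+2,0)&\text{if }n=0,\\
(2q+2,1)&\text{if }0<n<j,\\
(2q+1,0)&\text{if }n=j.
\end{cases}
\]
So $w(F_0)=q+\epsilon=3-h$. The curve $\tilde C$ has multiplicity one in
$F_0$, so $d(F_0)>4/5$ by \eqref{coefficient} and Lemma \ref{alpha}. Theorem
\ref{fibration} now gives
\[
\delta(X)\leq h+1+\sum_{F\neq F_0}w(F),\qquad\sum_{F\neq F_0}d(F)<\frac65.
\]
It remains to show that $\sum_{F\neq F_0}w(F)\leq4-h$.

By Theorem \ref{fibration}(1), at most two fibres $F\neq F_0$ have $w(F)>0$,
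and if there are two, then both have $d(F)<3/4$. If $h=0$, the sum is
therefore at most $\max\{3,2+2\}=4$. Each component of $D$ meets the strict
transform of at most one central curve, by Lemma \ref{centraldisjoint}. So if
$h=1$, Theorem \ref{fibration}(2) applies to all fibres with at most one
exception, and the sum is at most $\max\{3,2+1\}=3$. If $h=2$, one of the
sections meets $\tilde C$. Then Theorem \ref{fibration}(2) applies to every
$F\neq F_0$, and the sum is at most $\max\{2,1+1\}=2$.
\end{proof}

\subsection{Non-cyclic points in Picard number one}

When no curves are linked, we shall contract all the central curves, and we
need to bound the number of non-cyclic points which appear. Recall that such a
point is a quotient $\CC^2/G$ with $|G|\geq8$, where $G$ acts freely off the
origin.

\begin{lemma}\label{noncyclic}
Let $V$ be a log del Pezzo surface of Picard number one with $k$ non-cyclic
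points. Then $s(V)+k\leq6$. If $K_V^2>1$, then $k\leq1$.
\end{lemma}

\begin{proof}
By \cite{KeMc}, Corollary 1.8.1, the local fundamental groups $G_p$ of the
singular points satisfy $\sum_p(1-1/|G_p|)\leq3$. Since
$3\cdot\frac78+\frac12>3$, we cannot have both $s(V)=4$ and $k\geq3$. With
Theorem \ref{rankone}, this proves the first assertion.

The second is an application of the usual method of producing non-klt points
by counting sections. Suppose that $K_V^2>1$ and that $p_1,p_2$ are distinct
non-cyclic points. Choose a rational number $0<\theta<1$ with
$\theta^2K_V^2>1$. For large divisible $m$, the Cartier divisor $-m\theta K_V$
has $m^2\theta^2K_V^2/2+o(m^2)$ independent sections. Vanishing to order $2m$
on the smooth local cover at $p_i$ imposes
$2m^2/|G_{p_i}|+o(m^2)\leq m^2/4+o(m^2)$ conditions. So there is an effective
divisor $\Delta\sim_\QQ-\theta K_V$ such that $(V,\Delta)$ is not klt at $p_1$
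and not klt at $p_2$.

As $-(K_V+\Delta)$ is ample, the non-klt locus is connected by the
Koll\'ar--Shokurov theorem (\cite{K+}, Theorem 17.4). It is therefore a
reduced curve $\Gamma\leq\Delta$ through both points, and $-(K_V+\Gamma)$ is
ample because $\rho(V)=1$. The pair $(V,\Gamma)$ is not plt at a non-cyclic
point of $\Gamma$ (\cite{KoMo}, Theorem 4.15), nor where two components meet.
Either some component contains both $p_i$, or a component through $p_1$ meets
a component through $p_2$ at a third point. In both cases some component
$\Gamma_1$ contains two points where $(V,\Gamma)$ is not plt. By inversion of
adjunction (\cite{Kol}, Theorem 4.9), the different on the normalisation of
$\Gamma_1$ has degree at least $2$. So $(K_V+\Gamma)\cdot\Gamma_1\geq0$, a
contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{fanotype}}

By Example \ref{exfanotype}, it remains to prove that $\delta(X)\leq5$ for
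primitive $X$. By Proposition \ref{linkedcase}, we may assume that $X$ has no
$\PP^1$-fibration and no linked curves. Let $X\to V$ be the contraction of all
central curves, and let $k$ be their number. Then $\delta(X)=\delta(V)+k$, and
$V$ has at least $k$ non-cyclic points. The strict transform of a negative
curve on $V$ is a cusp curve whose union with any central curve is negative
definite. So it is disjoint from the central curves. Hence every negative
curve on $V$ is a cusp curve.

If $\rho(V)\geq3$, Proposition \ref{allcusp} gives $k=0$ and $\delta(X)=2$. If
$\rho(V)=1$, then $\delta(X)=s(V)+k-1\leq5$ by Lemma \ref{noncyclic}. If
$\rho(V)=2$, both extremal rays are spanned by cusp curves, so $-K_V$ is
ample. Let $V\to V_0$ be the contraction of one of them. Then $K_{V_0}^2>8/3$
by \eqref{numbers}, and $V_0$ has the same non-cyclic points as $V$. So
$k\leq1$ by Lemma \ref{noncyclic}, and $\delta(X)=s(V_0)+k\leq5$ by Theorem
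\ref{rankone}. \qed

\section{Counting along a fibration}\label{sec-fibration}

This section contains the proof of Theorem \ref{fibration}, whose notation we
keep. The use of the canonical bundle formula to limit the number of fibres
through singular points follows \cite{LX}, Lemma 3.4. What we need in addition
is the stronger bound $d(F)\geq3/4$ for certain fibres containing a fork.

\subsection{Setup}

Let $F$ be a singular fibre. A \emph{tip} of $F$ is a $(-1)$-curve in $F$
which meets only one other component. Let $t(F)$ be the number of tips. The
multiplicity of a $(-1)$-curve in $F$ is the sum of the multiplicities of its
neighbours, so every $(-1)$-curve of multiplicity one is a tip. Let $k(F)$ be
the number of central curves $C$ such that $F$ contains $\tilde C$ and its
three neighbours in $D$. By Lemma \ref{onefork}, $k(F)\leq1$.

\begin{lemma}\label{edges}
We have $w(F)\leq2+k(F)-t(F)-H\cdot D_F$. If $F$ is reduced, then
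$w(F)\leq0$.
\end{lemma}

\begin{proof}
By Lemma \ref{centraldisjoint}, the components of $F$ outside $D$ are
$(-1)$-curves, say $\ell_1$ of them, and $\ell_2$ pairwise disjoint strict
transforms of central curves. In the dual graph of $F$, collapse each
connected component of $D_F$ to a vertex. The resulting tree has
$c(F)+\ell(F)-1$ edges. By (F4), at most $2\ell_1-t(F)$ of them are incident
to $(-1)$-curves. The others join a central curve to $D_F$, and there are at
most $2\ell_2+k(F)$ of these. This gives the inequality.

If $F$ is reduced, each component $\Gamma$ has exactly $-\Gamma^2$ neighbours.
So the tips are the leaves of the dual graph, and $t(F)\geq2+k(F)$.
\end{proof}

\subsection{Fibres containing a fork}

\begin{proposition}\label{forkfibre}
Suppose that $k(F)=1$, and that $F$ has either no tip or a single tip, of
multiplicity one. Then $d(F)>3/4$.
\end{proposition}

\begin{proof}
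Let $C$ be the central curve counted by $k(F)$. Let $m$ be the multiplicity of
$\tilde C$ in $F$, let $1-\lambda$ be its coefficient in $B_Y$, and put
$\beta=-\tilde C^2$. Let $\Gamma_1,\Gamma_2,\Gamma_3$ be its neighbours in
$D$, with coefficients $\nu_i<1$ in $B_Y$. From $(K_Y+B_Y)\cdot\tilde C<0$,
$(K_Y+B_Y)\cdot\Gamma_i\leq0$ and $\Gamma_i^2\leq-2$, we get
\begin{equation}\label{balance}
\beta\lambda+\nu_1+\nu_2+\nu_3<2,\qquad\nu_i\geq\frac{1-\lambda}2.
\end{equation}
Removing the vertex $\tilde C$ divides the dual graph of $F$ into branches.
Let $G_i$ be the branch containing $\Gamma_i$.

Suppose that $G_i$ contains no tip and can be contracted to a smooth point,
and that this contraction raises $\tilde C^2$ by $n_i\geq1$. We claim that
\begin{equation}\label{branch}
n_i\lambda+\nu_i\geq\min\{1,\lambda+\tfrac12\}.
\end{equation}
If $n_i\geq2$, this follows from \eqref{balance}. If $n_i=1$, then $\Gamma_i$
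is the first exceptional curve in the sequence of blowups which produces
$G_i$. There is a $(-1)$-curve in $G_i$. It is not $\Gamma_i$ and is not a
tip, so it comes from blowing up a point on two exceptional curves. Follow the
infinitely near points leading to it, and stop after blowing up the first one
which lies on two exceptional curves. We obtain a contraction $Y\to Y'$ which
turns $G_i$ into a chain \eqref{chain}, with $R_1$ the image of $\Gamma_i$.
The pushforward of $-(K_Y+B_Y)$ is nef. Let $\mu_l$ be the coefficient of
$R_l$ in the pushforward of $B_Y$, and put $\mu_0=1-\lambda$. Intersecting
with $R_1,\ldots,R_j$ gives
\[
2\mu_l\geq\mu_{l-1}+\mu_{l+1}\quad(1\leq l<j),\qquad3\mu_j\geq1+\mu_{j-1}.
\]
If the minimum of $\mu_0,\ldots,\mu_j$ were less than both $\mu_0$ and $1/2$,
the inequality at the largest index attaining it would fail. So
$\nu_i=\mu_1\geq\min\{1-\lambda,1/2\}$, which proves \eqref{branch}.

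Now contract $(-1)$-curves of $F$ other than $\tilde C$ for as long as
possible. At the end, $\tilde C$ is either the whole fibre or its only
$(-1)$-curve. In the first case $m=1$. In the second $m\geq2$, because a fibre
has canonical degree $-2$.

Suppose that $m\geq2$. By (F4), one of the three branches, say $G_1$, has been
contracted to a point. This point lies on no component but $\tilde C$, so all
multiplicities in $G_1$ are divisible by $m$, and $G_1$ contains no tip. Also
$\beta\geq1+n_1$. From \eqref{balance} and \eqref{branch} we get
\[
2>\lambda+\min\{1,\lambda+\tfrac12\}+(1-\lambda).
\]
So $\lambda<1/2$, and $d(F)\geq1-\lambda/m>3/4$.

Suppose that $m=1$. Then all three branches have been contracted. At least two
of them, say $G_1$ and $G_2$, contain no tip, and $\beta\geq n_1+n_2+1$. We
get
\[
2>2\min\{1,\lambda+\tfrac12\}+\lambda+\frac{1-\lambda}2.
\]
So $\lambda<1/5$, and $d(F)\geq1-\lambda>4/5$.
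\end{proof}

\subsection{Proof of Theorem \ref{fibration}}

The dual graph of $D$ is a forest with $s(X)$ components, so
\[
s(X)\leq h+\sum_F\bigl(c(F)-H\cdot D_F\bigr).
\]
Subtracting the number of components of $D$ from $\rho(Y)$ gives
\[
\rho(X)=2-h+\sum_F\bigl(\ell(F)-1\bigr).
\]
The bound for $\delta(X)$ follows.

Write $\varphi:Y\to\PP^1$ for the fibration. Since $-(K_Y+B_Y)$ is nef and
big, there are a rational number $\eta>0$ and a divisor $B^+\geq B_Y$ such
that $(Y,B^+)$ is klt and $K_Y+B^+\sim_\QQ-\eta F$. The canonical bundle
formula (\cite{Amb}, Theorem 0.1) states that
\[
K_Y+B^+\sim_\QQ\varphi^*(K_{\PP^1}+\Delta+M),
\]
where $\deg M\geq0$ and the coefficient of a point $z$ in $\Delta$ is one minus
the log canonical threshold of $\varphi^*z$ with respect to $(Y,B^+)$. This
coefficient is at least $d(\varphi^*z)$. Taking degrees gives
$\sum d(F)\leq2-\eta$.

For parts 1 and 2 we may assume that $F$ is singular. By Lemma \ref{edges},
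$w(F)\leq3$. If $w(F)\geq1$, then $F$ is not reduced, so $d(F)\geq1/2$. If
$w(F)=3$, then $k(F)=1$ and $t(F)=0$, and Proposition \ref{forkfibre} applies.
This proves part 1.

In part 2, the component met by the section has multiplicity one. So it lies
in $D$ or is a tip, and $t(F)+H\cdot D_F\geq1$. Lemma \ref{edges} gives
$w(F)\leq2$. If equality holds, then $k(F)=1$, and $F$ has no tip except
possibly the component met by the section. So Proposition \ref{forkfibre}
applies again. \qed

\section{Concluding remarks}

The smooth locus of a complex surface $X$ of Fano type has Euler
characteristic $2-\delta(X)$. Our theorems say that this number is at least
$-3$, and at least $-2$ if $X$ is log del Pezzo. Theorem \ref{fanotype} also
gives further information about log del Pezzo surfaces. If such a surface $X$
has $k$ non-cyclic points, then extracting the branching curves of their forks
gives a surface of Fano type, so $s(X)+k\leq\rho(X)+5$.

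Our argument uses the bigness of $-K_X$ throughout. It does not address the
larger class of log canonical pairs with $-(K_X+B)$ merely nef, which is also
considered in \cite{LX}.

\end{document}
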